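\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\PSL{\mathrm{PSL}}
\newcommand\G{\Gamma}
\newcommand\ft{\mathfrak{t}}
\newcommand\fs{\mathfrak{s}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\End{\mathrm{End}}
\newcommand\Sym{\mathrm{Sym}}
\newcommand\tr{\operatorname{tr}}
\newcommand\im{\operatorname{Im}}

\begin{document}

\title[Faithful representations of $3$-manifold groups]{A uniform dimension for faithful representations of $3$-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
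Let $M$ be a connected $3$-manifold. For compact $M$, the proof that $\pi_1(M)$ is linear was recently completed by Wise and by Wu--Ye, with a dimension that depends on $M$. Thurston had asked whether dimension four always suffices. Button showed that it does not, and the existence of any uniform dimension remained open.

Using deformations of the geometric pieces of $M$ over Artinian rings, we prove that for every $M$, compact or not, there is an embedding
$$\pi_1(M)\hookrightarrow \GL(N,\C),\qquad N=16386.$$
This answers Problem 3.37(b) of the K3 problem list.
\end{abstract}

\maketitle

\section*{Introduction}

A basic question about the representation varieties $\Hom(\G,\GL(n,\C))$ of a $3$-manifold group $\G$ is for which $n$ they contain a faithful point. Thurston asked whether every finitely generated $3$-manifold group embeds in $\GL(4,\R)$ \cite[Problem 3.33]{Kirby}. Button \cite{Button} found closed graph manifolds for which dimension four fails over every field, and asked whether a larger dimension works for all $3$-manifolds at once. This is Problem 3.37(b) of \cite{K3}.

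Without a bound on the dimension, the compact case is now settled. Geometrization and the work of Liu \cite{Liu} and Przytycki--Wise \cite{PW} left open only the closed graph manifolds with no metric of non-positive curvature. Wise \cite{Wise} and Wu--Ye \cite{WY} proved that these have finite covers whose groups are linear in dimension $5$ and $73$ respectively. All these proofs use covers of uncontrolled degree, so they give no uniform bound.

Our main result, Theorem \ref{thm:general}, is that \emph{the fundamental group of every connected $3$-manifold embeds in $\GL(16386,\C)$}. The manifold need not be compact or orientable, and the group need not be finitely generated. We have not tried to optimize the constant. By Hilbert's basis theorem, the result contains the theorem of Groves--Hull--Liang \cite{GHL} that $3$-manifold groups form an equationally noetherian family.

The main difficulty is to find representations of the JSJ pieces which agree on the tori. Falbel and Guilloux \cite{FG}, extending a bound of Thurston \cite{Thurston}, showed that suitable components of the $\SL(n,\C)$-character variety of a piece with $t$ boundary tori have dimension at least $(n-1)t$. At the geometric representation the dimension is exactly $(n-1)t$, by Menal-Ferrer and Porti \cite{MP}. Each gluing imposes $2(n-1)$ conditions. For a closed manifold no parameter is left, and the count gives neither existence nor faithfulness.

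We use these deformations only to finite order, over the ring $\C[y]/(y^5)$. This gives reducible representations of dimension $16$ of each piece, which have its adjoint holonomy as a composition factor. The restriction to a boundary torus is described, to leading order, by a binary sextic, and the piece imposes only three \emph{linear} equations on it. Sextics have seven coefficients, so the equations coming from the two sides of a torus can be solved together. The solution degenerates for a few values of a cross-ratio. For hyperbolic pieces, the orientation of $M$ excludes these values.

Once the pieces agree, faithfulness is obtained by bending, with Shalen's leading coefficient method \cite{Shalen}. We use the unipotent form of this method given by Wise \cite{Wise}; see also \cite{DT,WY}.

Section \ref{s:simple} treats manifolds whose pieces are all hyperbolic, and contains the main construction. Section \ref{s:background} collects facts on Seifert pieces. These allow one more degenerate value of the cross-ratio, which is dealt with in Section \ref{s:general}.

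\section{A simple case}\label{s:simple}

Let $M$ be a closed oriented $3$-manifold, cut along a non-empty finite family of disjoint incompressible tori into pieces $M_v$ with groups $\G_v$. The pieces are the vertices of a graph and the tori are its edges. A \emph{half-edge} $h$ at $v$ is a boundary component of $M_v$, and $\bar h$ is the one glued to it. We fix peripheral subgroups $P_h\subset\G_v$, identify $P_h$ with $P_{\bar h}$, and put $\ft_h=P_h\otimes\C$.

The boundary orientation gives an intersection form on $\ft_h$, and hence a Hermitian form $q_h(u)=i\,\bar u\cdot u$. Its isotropic lines are the real lines, and $q_{\bar h}=-q_h$.

\begin{thm}\label{thm:simple}
If the interior of every piece is hyperbolic of finite volume, then $\pi_1(M)$ embeds in $\GL(256,\C)$.
\end{thm}

We state the steps of the proof in the form needed later.

\subsection{Representations of a torus}

Let $P\cong\Z^2$ and $\ft=P\otimes\C$, and let $O=\bigoplus O_k$ be the symmetric algebra of $\ft$. By taking logarithms, we identify unipotent representations of $P$ with finite-dimensional $O$-modules on which $\ft$ acts nilpotently. The modules we need come from classical apolarity.

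\begin{defi}
A linear form $\varphi$ on $O_6$ is \emph{non-degenerate} if the bilinear form $\varphi(QQ')$ on $O_3$ is non-degenerate. We then put
$$I_\varphi=\{Q\in O_4\mid \varphi(QO_2)=0\}$$
and choose $\varpi\in O_6$ with $\varphi(\varpi)=1$. For $\lambda\in I_\varphi^*$, let $A(\varphi,\lambda)$ be the quotient of $O$ by the ideal generated by $O_7$, $\ker\varphi$ and the elements $Q-\lambda(Q)\varpi$, $Q\in I_\varphi$.
\end{defi}

This module does not depend on $\varpi$. It is unchanged if $\varphi$ and $\lambda$ are multiplied by the same non-zero scalar.

\begin{defi}
A \emph{framing} is an ordered pair $(f,l)=(\C Y,\C X)$ of distinct lines of $\ft$. The form $\varphi$ is \emph{adapted} to it if
$$\varphi(Y^6)=\varphi(XY^5)=\varphi(X^3Y^3)=0,\qquad \varphi(X^2Y^4)\neq0.$$
\end{defi}

\begin{lem}\label{lem:ideal}
Let $\varphi$ be adapted to $(\C Y,\C X)$. Write $\mu_k=\varphi(X^kY^{6-k})$, normalized by $\mu_2=1$, and put
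$$G=X^3-\mu_4XY^2-\mu_5Y^3,\qquad b=\mu_6-\mu_4^2.$$
Then $\varphi$ is non-degenerate if and only if $b\neq0$. In that case $YG$ and $XG-bY^4$ form a basis of $I_\varphi$. The ideal they generate has codimension $16$ and contains $\ker\varphi$ and $O_7$. Moreover $\dim A(\varphi,\lambda)\leq16$ for all $\lambda$.
\end{lem}

\begin{proof}
We have $\varphi(GY^3)=\varphi(GXY^2)=\varphi(GX^2Y)=0$ and $\varphi(GX^3)=b$. So both quartics lie in $I_\varphi$, and $\varphi$ is degenerate if $b=0$.

If $b\neq0$ the quartics are coprime. The quotient of $O$ by them is then a graded complete intersection. Its Hilbert function is $1,2,3,4,3,2,1$, and multiplication into degree $6$ is a perfect pairing. Since $\varphi$ induces an isomorphism from the part of degree $6$ to $\C$, all assertions but the last follow. The last one holds because the two quartics are lowest-degree terms of relations of $A(\varphi,\lambda)$.
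\end{proof}

Up to a scalar, $YG$ is the only element of $I_\varphi$ divisible by $Y$. We denote its annihilator by $L(\varphi,f)$. It is a line in the plane $I_\varphi^*$, spanned by the form ``coefficient of $X^4$''.

\begin{lem}\label{lem:match}
Let $(f_1,l_1)$ and $(f_2,l_2)$ be framings of $\ft_h$ with $f_1\neq f_2$. In each of the following cases there is a non-degenerate $\varphi$ adapted to both.
\begin{itemize}
\item[(a)] $l_1\neq f_2$ and $l_2\neq f_1$; $q_h\geq0$ on $f_1,l_1$ and $q_h\leq0$ on $f_2,l_2$; and the four lines are not all real.
\item[(b)] $l_1\neq f_2$ and $l_2\neq f_1$, and the four lines are rational.
\item[(c)] $l_1=f_2$ and $l_2=f_1$.
\end{itemize}
In case {\rm(a)} we have in addition $L(\varphi,f_1)\neq L(\varphi,f_2)$.
\end{lem}

\begin{proof}
Write $f_i=\C Y_i$, $l_1=\C(Y_2-c_1Y_1)$ and $l_2=\C(Y_1-c_2Y_2)$. We define $\varphi$ by its values $m_k=\varphi(Y_1^{6-k}Y_2^k)$. It is adapted to both framings if
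$$m_0=m_1=m_5=m_6=0,\qquad m_3=3c_1m_2=3c_2m_4,\qquad m_2m_4\neq0.$$
The determinant of the form $\varphi(QQ')$ on $O_3$ is then
$$D=m_2^2m_4^2-3m_2m_3^2m_4+m_3^4.$$
In case (c) we take $(m_2,m_3,m_4)=(1,0,1)$, so that $D=1$. In the other cases the cross-ratio $\kappa=c_1c_2$ is not zero. We take $(m_2,m_3,m_4)=(c_2,3\kappa,c_1)$ and get
$$D=\kappa^2(1-27\kappa+81\kappa^2).$$
This vanishes only if $\kappa=(3\pm\sqrt5)/18$, which settles (b).

If $D\neq0$ and $L(\varphi,f_1)=L(\varphi,f_2)$, then a non-zero element of $I_\varphi$ is divisible by $Y_1Y_2$. The form $\varphi(Y_1Y_2QQ')$ on $O_2$ is then degenerate. Its determinant is $m_3(2m_2m_4-m_3^2)=3\kappa^2(2-9\kappa)$, so $\kappa=2/9$.

To prove (a), it is thus enough to exclude $\kappa\in(0,1)$. In that case, after rescaling $Y_1$, we have $0<c_1<1/c_2$. The polynomial $u\mapsto q_h(Y_2-uY_1)$ of the real variable $u$ is convex, since $q_h(Y_1)\geq0$. It is non-positive at $0$ and at $1/c_2$, and non-negative at $c_1$. Hence it is identically zero and the four lines are real, a contradiction.
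\end{proof}

\subsection{Representations of a piece}\label{ss:piece}

Let $M_v$ be a hyperbolic piece with holonomy $\rho:\G_v\to\PSL(2,\C)$. On $P_h$ we have $\log\rho(c)=z_h(c)n_h$, where $n_h\in\mathfrak{sl}_2$ is a non-zero nilpotent element and $z_h$ is a non-zero linear form on $\ft_h$. We put
$$f_h=\ker z_h$$
and choose $c_h\in P_h$ with $z_h(c_h)\neq0$. Let $S=\Sym^2\C^2$. Under $\PSL(2,\C)$ we have $\mathfrak{sl}(S)=\fs_2\oplus\fs_4$, with $\fs_k\cong\Sym^k\C^2$. We shall use three properties of $\rho$.
\begin{itemize}
\item[(P1)] $\tr\big(n_h\,\rho(\gamma)n_{h'}\rho(\gamma)^{-1}\big)\neq0$, unless $h=h'$ and $\gamma\in P_h$.
\item[(P2)] There is a holomorphic family $\rho_s$ with $\rho_0=\rho$, where $s=(s_h)$ has one coordinate for each half-edge at $v$, such that the functions $\tr^2\rho_s(c_h)-4$ are local coordinates at $s=0$.
\item[(P3)] The restriction $H^1(\G_v,\fs_k)\to\bigoplus_hH^1(\langle c_h\rangle,\fs_k)$ is onto for $k=2,4$.
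\end{itemize}

The trace in (P1) vanishes only if the two nilpotent elements fix the same point at infinity. So (P1) says that the cusps are pairwise inequivalent and have stabilizers $P_h$.

For the other two we use the main theorem of \cite{MP}: \emph{given one non-trivial peripheral element for each cusp, the $n-1$ non-constant coefficients of their characteristic polynomials are local holomorphic coordinates on the $\SL(n,\C)$-character variety at the $(n-1)$-st symmetric power of a lift of $\rho$.} For $n=2$, where it is due to Thurston, this gives (P2). For $n=3$ it gives (P3). Indeed $c_h$ acts on $S$ as a regular element, so the differential of the characteristic polynomial identifies $H^1(\langle c_h\rangle,\mathfrak{sl}(S))$ with $\C^2$.

\begin{prop}\label{prop:piece}
Assume {\rm(P2)} and {\rm(P3)}. Let $\alpha:\G_v\to\C$ be a homomorphism whose linear extension to $\ft_h$ is non-zero on $f_h$ for every $h$ at $v$, and let $l_h\subset\ft_h$ be its kernel. For every $h$, let $\varphi_h$ be non-degenerate and adapted to $(f_h,l_h)$.

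Then there are affine lines $\Lambda_h\subset I_{\varphi_h}^*$, parallel to $L(\varphi_h,f_h)$, with the following property. For any choice of points $\lambda_h\in\Lambda_h$, there is a representation $V$ of $\G_v$ of dimension $16$ such that
$$V|_{P_h}\cong A(\varphi_h,\lambda_h)\quad\text{for all }h.$$
It has an invariant filtration whose quotients are five copies of $S$ and one trivial representation.
\end{prop}

\begin{proof}
For each $h$, choose generators $X$ of $l_h$ and $Y$ of $f_h$ with $\alpha(Y)=1$. We normalize $\varphi_h$ and use the notation $\mu_k,G,b$ of Lemma \ref{lem:ideal}.

For small $s$, the map $\log\rho_s$ extends to a linear map $\ft_h\to\mathfrak{sl}_2$ with commuting values. Its value $K_h(s)$ at $X$ is not zero, so its value at $Y$ is $\tau_h(s)K_h(s)$, with $\tau_h$ holomorphic and $\tau_h(0)=0$. The function $\tr^2\rho_s(c_h)-4$ is a unit multiple of $\det K_h(s)$. By (P2) we may change parameters so that $K_h(s)^2=s_h\,\mathrm{Id}$ for all $h$.

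\smallskip
\noindent{\bf Construction.} Let $B=\C[y]/(y^5)$. Write $\C^2\otimes\C^2=S\oplus\C\omega$, and let $\End(S)$ act by zero on $\omega$. Take two arbitrary complex vectors $s=(s_h)$, $s'=(s'_h)$ and cocycles $\zeta\in Z^1(\G_v,\fs_4)$, $\zeta'\in Z^1(\G_v,\fs_2)$. On $B\otimes\C^2\otimes\C^2$ put
$$R(\gamma)=e^{\alpha(\gamma)y}\,\big(1+y^3\zeta(\gamma)+y^4\zeta'(\gamma)\big)\,\big(\rho_{sy^2}(\gamma)\otimes\rho_{s'y^2}(\gamma)\big).$$
Here $sy^2$ and $s'y^2$ are substituted into the Taylor series of the family. The tensor product is formed with lifts to $\SL(2,B)$ which agree modulo $y$, so it has no sign ambiguity.

The last factor is $\rho\otimes\rho$ modulo $y^2$, and $y^3y^2=0$. It follows that $R$ is a representation, and that it preserves $BS\oplus y^2B\omega$ and $y^3B\omega$. We set
$$V=(BS\oplus y^2B\omega)\,/\,y^3B\omega.$$
This has dimension $16$. The filtration by powers of $y$ has quotients $S$, $S$, $S\oplus\C$, $S$, $S$.

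\smallskip
\noindent{\bf Normal form on a torus.} Fix $h$. In a basis $\epsilon_0,\epsilon_1$ of $\C^2$ depending holomorphically on $s$, we have $K_h(s)=e_++s_he_-$, where $e_\pm$ are the elementary matrices with $e_+\epsilon_0=\epsilon_1$ and $e_-\epsilon_1=\epsilon_0$. We use these bases on the two tensor factors. They agree modulo $y^2$, so the description of $V$ is unchanged. Put $E_\pm=e_\pm\otimes1+1\otimes e_\pm$.

The cocycles add a term $y^3\xi(c)+y^4\xi'(c)$ to $\log R(c)$, where $\xi:\ft_h\to\fs_4$ and $\xi':\ft_h\to\fs_2$ are linear. By the formula for the differential of the exponential, $\xi(c_h)\equiv\zeta(c_h)$ and $\xi'(c_h)\equiv\zeta'(c_h)$ modulo the image of $\operatorname{ad}E_+$.

Since the actions of $X$ and $Y$ commute, $\xi(Y)$ and $\xi'(Y)$ commute with $E_+$. They are therefore multiples of $E_+^2$ and $E_+$, and lie in the image of $\operatorname{ad}E_+$. Conjugating by an element of $1+y^3\fs_4+y^4\fs_2$, we arrange that $\xi(X)=g_hE_-^2$ and $\xi'(X)=p_hE_-$. Now $H^1(\langle c_h\rangle,\fs_k)=\fs_k/[E_+,\fs_k]$. So by (P3) the numbers $g_h$ and $p_h$ can be prescribed arbitrarily, for all $h$ at the same time.

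The elements $X$ and $Y$ now act as
\begin{align*}
X&=E_++y^2(s_h\,e_-\otimes1+s'_h\,1\otimes e_-)+g_hy^3E_-^2+p_hy^4E_-,\\
Y&=y+\tau_h(sy^2)\,(e_++s_hy^2e_-)\otimes1+\tau_h(s'y^2)\,1\otimes(e_++s'_hy^2e_-)\\
&\qquad+g'_hy^3E_+^2+p'_hy^4E_+,
\end{align*}
where we have no control over $g'_h$ and $p'_h$. Grade $V$ by $\deg\epsilon_0=0$ and $\deg\epsilon_1=\deg y=1$. The degrees in $V$ range from $0$ to $6$, and the two operators split into homogeneous parts
$$X=X^{(1)}+X^{(3)},\qquad Y=y+Y^{(3)}+Y^{(5)}.$$
Here $X^{(3)}=p_hy^4E_-$, and $Y^{(3)}$ depends only on $s$ and $s'$.

\smallskip
\noindent{\bf Leading terms.} Put $w_j=E_+^j(\epsilon_0\otimes\epsilon_0)$ and $\omega=\epsilon_0\otimes\epsilon_1-\epsilon_1\otimes\epsilon_0$, so that $E_-w_1=2w_0$ and $E_-w_2=2w_1$. With $\sigma=s_h+s'_h$ and $\delta=s_h-s'_h$ we find
\begin{align*}
X^{(1)}w_0&=w_1,& X^{(1)}w_2&=\sigma y^2w_1+4g_hy^3w_0+\delta y^2\omega,\\
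X^{(1)}w_1&=w_2+\sigma y^2w_0,& X^{(1)}(y^2\omega)&=-\delta y^4w_0.
\end{align*}
For every $h$, we fix $s_h,s'_h,g_h$ so that $2\sigma=\mu_4$, $4g_h=\mu_5$ and $\delta^2=-b$. Then
$$G(X^{(1)},y)\,w_0=\delta y^2\omega.$$
Hence $YG$ and $XG-bY^4$, evaluated at $(X^{(1)},y)$, kill $w_0$. As $\delta\neq0$, the vector $w_0$ generates $V$ under $X^{(1)}$ and $y$. It therefore generates $V$ as an $O$-module.

\smallskip
\noindent{\bf Correction terms.} The space $O_7$ kills $w_0$, and $O_6$ acts on $w_0$ through the leading terms. By Lemma \ref{lem:ideal}, an element $Q\in O_6$ thus sends $w_0$ to $\varphi_h(Q)\,y^4w_2$.

Let $Q\in I_{\varphi_h}$. The vector $Qw_0$ has no component of degree $4$ by the previous step. It has none of degree $5$, because $X$ and $Y$ have only parts of odd degree. So $Qw_0=\lambda_h(Q)\,y^4w_2$ for some $\lambda_h\in I_{\varphi_h}^*$. Thus $V$ is a quotient of $A(\varphi_h,\lambda_h)$, and the two are isomorphic by dimension.

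To compute $\lambda_h(Q)$, we sum over the ways of replacing, in each monomial $X^iY^{4-i}$, one factor by its part of degree $3$ and the others by their parts of degree $1$. The terms involving $Y^{(3)}$ give a form $\lambda_h^0$ which is independent of $\zeta'$. The terms involving $X^{(3)}$ vanish if $i<4$, since $y^5=0$. For $i=4$ they add up to
$$p_hy^4\sum_{j=0}^3E_+^jE_-E_+^{3-j}w_0=4p_h\,y^4w_2.$$
Therefore $\lambda_h=\lambda_h^0+4p_h\cdot(\text{coefficient of }X^4)$. Since the $p_h$ are arbitrary, we may take $\Lambda_h=\lambda_h^0+L(\varphi_h,f_h)$.
\end{proof}

\subsection{Bending}

The next lemma is the argument of \cite[Section 4]{Wise}, which goes back to \cite{Shalen}. We include the short proof.

\begin{lem}\label{lem:bend}
Consider a finite connected graph of countable groups $\G_v$, with edge groups $P_h$ and base vertex $v_0$. Let $W_v$ be complex representations of the $\G_v$ of dimension $n$. For each half-edge $h$ at $v$, with $\bar h$ at $v'$, suppose given a $P_h$-isomorphism $J_h:W_{v'}\to W_v$ and $P_h$-invariant elements $x_h\in W_v$, $\psi_h\in W_v^*$, both non-zero, such that:
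\begin{itemize}
\item $J_{\bar h}=J_h^{-1}$, $\;J_hx_{\bar h}=x_h$, $\;\psi_hJ_h=\psi_{\bar h}$ and $\psi_h(x_h)=0$;
\item for $h,h'$ at $v$ and $\gamma\in\G_v$, we have $\psi_h(\gamma x_{h'})\neq0$ unless $h=h'$ and $\gamma\in P_h$.
\end{itemize}
Then the fundamental group has a representation of dimension $n$ whose kernel is contained in $\G_{v_0}$.
\end{lem}

\begin{proof}
Put $J_h(u)=J_h\pm u\,x_h\psi_{\bar h}$, with opposite signs for $h$ and $\bar h$. These maps are $P_h$-equivariant and $J_h(u)J_{\bar h}(u)=1$. So for each $u\in\C$ we get a representation, which sends a loop $\gamma_0h_1\gamma_1\cdots h_k\gamma_k$ at $v_0$ to $\gamma_0J_{h_1}(u)\gamma_1\cdots J_{h_k}(u)\gamma_k$.

An element outside $\G_{v_0}$ is given by a reduced loop with $k\geq1$. The coefficient of $u^k$ in its image is
$$\pm\prod_{j=1}^{k-1}\psi_{\bar h_j}(\gamma_jx_{h_{j+1}})\cdot(\gamma_0x_{h_1})(\psi_{\bar h_k}\gamma_k)\neq0.$$
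So this element is in the kernel for only finitely many $u$. It remains to choose $u$ outside a countable set.
\end{proof}

\begin{lem}\label{lem:kernel}
Suppose that every piece of $M$ has a representation satisfying {\rm(P1)}, that $P_h\neq\G_v$, and that $f_h\neq f_{\bar h}$ for all $h$. Then a normal subgroup $H$ of $\pi_1(M)$ contained in a vertex group is trivial.
\end{lem}

\begin{proof}
The group $H$ fixes every point of a vertex orbit in the Bass--Serre tree. This orbit has more than one point, so $H$ fixes an edge, and $H\subset P_h$ for some $h$. If $z_h$ were non-zero on $H$, then $\rho(\G_v)$ would preserve the line $\C n_h$, against (P1). The same applies to $\bar h$, so $H\subset f_h\cap f_{\bar h}=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:simple}}\label{ss:proofsimple}

Choose the holonomies of the hyperbolic pieces compatibly with the orientation of $M$. The isomorphisms $z_h:P_h\otimes\R\to\C$ then all preserve, or all reverse, the boundary orientation. After replacing all the holonomies by their complex conjugates if necessary, we have
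\begin{equation}\label{eq:positive}
q_h>0\text{ on }f_h\quad\text{for every half-edge $h$ at a hyperbolic piece.}
\end{equation}

The kernel of $H_1(\partial M_v,\Q)\to H_1(M_v,\Q)$ is isotropic, so it contains no $P_h$. A generic homomorphism $\alpha_v:\G_v\to\Q$ is therefore non-zero on every $P_h$. Its kernels $l_h$ are rational lines, hence distinct from $f_h$ and $f_{\bar h}$.

Lemma \ref{lem:match}(a) gives a form $\varphi_h=\varphi_{\bar h}$ on each edge, and Proposition \ref{prop:piece} then gives affine lines $\Lambda_h$ and $\Lambda_{\bar h}$ in the plane $I^*_{\varphi_h}$. They are not parallel, so they meet. Using the intersection points, we obtain representations $V_v$ of dimension $16$ whose restrictions to the two sides of each torus are isomorphic.

We apply Lemma \ref{lem:bend} to $W_v=\End(V_v)$, with the maps $J_h$ induced by these isomorphisms. For each edge choose an element of $\ft_h$ outside $f_h\cup f_{\bar h}$, and let $N_h$, $N_{\bar h}$ be the nilpotent operators by which it acts on the two sides. Put $x_h=N_h$ and $\psi_h=\tr(N_h\,\cdot)$, so that $\psi_h(x_h)=0$. The number
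\begin{equation}\label{eq:trace}
\psi_h(\gamma x_{h'})=\tr_{V_v}(N_h\,\gamma N_{h'}\gamma^{-1})
\end{equation}
can be computed on the quotients of the filtration of $V_v$. It is therefore a non-zero multiple of the trace in (P1). Lemmas \ref{lem:bend} and \ref{lem:kernel} give a faithful representation of dimension $16^2=256$. \qed

\section{Background on Seifert pieces}\label{s:background}

We refer to \cite{AFW,ScottGeom} for geometrization and Seifert manifolds, and to \cite[Chapter 13]{Thurston} for $2$-orbifolds.

\subsection{The decomposition}

\begin{lem}\label{lem:cover}
A closed orientable prime $3$-manifold which is not geometric has a cover of degree at most $2$ that splits along a non-empty family of incompressible tori as follows. Each piece is either hyperbolic of finite volume, or Seifert fibred over an orientable orbifold of negative Euler characteristic. Where two Seifert pieces meet, their fibres have different slopes.
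\end{lem}

\begin{proof}
Each JSJ piece is hyperbolic, or Seifert fibred over an orbifold of negative Euler characteristic, or a twisted $I$-bundle over the Klein bottle. We fibre the latter over the M\"obius band. Two such $I$-bundles are not adjacent, since their union would be geometric.

The orientation characters of the bases vanish on the boundary tori, so they extend to a homomorphism from the fundamental group to $\Z/2$. In the associated cover all bases are orientable. Each twisted $I$-bundle becomes $T^2\times I$, which we collapse to a torus.

If the neighbour of such an $I$-bundle is a Seifert piece, the two fibre slopes on the new torus are exchanged by the deck involution. The only slopes it fixes are the fibres of the two Seifert fibrations of the $I$-bundle. By minimality of the JSJ decomposition, the neighbouring fibre is neither of these, so the two slopes differ.
\end{proof}

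\subsection{Deformations of Fuchsian groups}\label{ss:fuchsian}

Let $M_v$ be a Seifert piece as in Lemma \ref{lem:cover}. Its regular fibre $Y$ is central in $\G_v$. The quotient $\Delta=\G_v/\langle Y\rangle$ is the group of the base, a free product of cyclic groups. Let $c_h\in P_h$ project to the oriented boundary curve of the base, and define $z_h$ by $z_h(c_h)=1$, $z_h(Y)=0$. Thus $f_h=\C Y$.

The base has a hyperbolic structure with cusps, with holonomy $\rho$. It also has hyperbolic structures with geodesic boundary of arbitrary prescribed lengths $\ell_h>0$. We write $\theta$ for the holonomy of such a structure.

Let $\Delta$ act on $\fs_k$ through $\rho$ or $\theta$. By the exact sequence of the pair and Poincar\'e duality, the cokernel of
$$H^1(\Delta,\fs_k)\to\bigoplus_hH^1(\langle c_h\rangle,\fs_k)$$
injects into $H_0(\Delta,\fs_k)=0$. Moreover $H^2(\Delta,\fs_2)=0$, so $\Hom(\Delta,\PSL(2,\C))$ is smooth at $\rho$ and $\theta$, with tangent space $Z^1(\Delta,\fs_2)$. The squared traces of the $c_h$ therefore define a submersion at both points.

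It follows that $\rho$ satisfies (P2) and (P3), with deformations and cocycles which factor through $\Delta$. It satisfies (P1) for the same reason as before. It also follows that $\theta$ lies in a holomorphic family parametrized by the complex boundary lengths.

\subsection{Framings and charge}\label{ss:charge}

Since $H^2(\Delta,\Q)=0$, there is a homomorphism $\alpha^0:\G_v\to\Q$ with $\alpha^0(Y)=1$. Let $X_h^0\in\ft_h$ be defined by $\alpha^0(X_h^0)=0$ and $z_h(X_h^0)=1$. The intersection number $X_h^0\cdot Y=\pm1$ does not depend on $h$. We orient the base so that
$$q_h(X_h^0+tY)=2\im t.$$

A homomorphism $\Delta\to\C$ can take any values $t_h$ on the $c_h$, subject only to $\sum t_h=0$. Subtracting it from $\alpha^0$, we get $\alpha_v$ with $\alpha_v(Y)=1$ and with kernels
$$l_h=\C X_h,\qquad X_h=X_h^0+t_hY.$$
When the $t_h$ are rational we take $\alpha_v$ rational.

We keep convention \eqref{eq:positive} for the hyperbolic pieces. Then $f_h\neq f_{\bar h}$ on every edge, and we define $r_h$ by $f_{\bar h}=\C(X_h^0+r_hY)$. This number is rational if the neighbouring piece is Seifert, and $\im r_h<0$ if it is hyperbolic. Put
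$$k_v=\sum_hr_h.$$
For a graph manifold this is the usual charge, up to sign. If $k_v=0$, then $v$ has no hyperbolic neighbour.

\section{The general case}\label{s:general}

Manifolds are assumed to be second countable.

\begin{thm}\label{thm:general}
Let $M$ be a connected $3$-manifold, possibly non-compact, non-orientable or with boundary. Then $\pi_1(M)$ embeds in $\GL(16386,\C)$.
\end{thm}

Until the end of Section \ref{ss:gluing}, $M$ is closed, oriented and decomposed as in Lemma \ref{lem:cover}. The new difficulty is that homology may force $l_h=f_{\bar h}$, which gives $\kappa=0$. Lemma \ref{lem:match} then requires $l_{\bar h}=f_h$ as well. We shall arrange this except at certain Seifert vertices, where we use a different representation.

\subsection{Two lemmas for Seifert pieces}

In both lemmas $M_v$ is a Seifert piece, and $\alpha_v$ is as in Section \ref{ss:charge}.

\begin{lem}\label{lem:seifert}
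Let the $\varphi_h$ be non-degenerate and adapted to $(f_h,l_h)$. There are forms $\lambda_h^1\in I_{\varphi_h}^*\setminus L(\varphi_h,f_h)$ such that, for any complex numbers $\beta_h$ with $\sum\beta_h=0$, Proposition \ref{prop:piece} holds with
$$\Lambda_h=\beta_h\lambda_h^1+L(\varphi_h,f_h).$$
\end{lem}

\begin{proof}
Follow the proof of Proposition \ref{prop:piece} with $X=X_h$, using deformations and cocycles of $\Delta$. The fibre $Y$ acts exactly as $y$, so $\lambda_h^0=0$.

Choose $\beta:\Delta\to\C$ with $\beta(c_h)=\beta_h$, and multiply $R$ by $e^{\beta y^3}$. This adds $\beta_hy^3$ to $X^{(3)}$. It therefore adds $\beta_h\lambda_h^1$ to $\lambda_h$, where $\lambda_h^1(Q)=\varphi_h(Y^3\partial_XQ)$. Finally $\lambda_h^1(YG)=3\mu_2\neq0$.
\end{proof}

For a real-valued homomorphism $\eta$, we write $U(\eta)$ for the four-dimensional representation $e^\eta\oplus1\oplus1\oplus e^{-\eta}$. For instance $(\theta\otimes\theta)|_{P_h}\cong U(\ell_hz_h)$.

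\begin{lem}\label{lem:special}
Suppose that $l_h\neq f_{\bar h}$ for every $h$ at $v$, and fix lengths $\ell_h>0$. There are non-degenerate forms $\varphi_h$ adapted to $(f_{\bar h},f_h)$, and lines $\Lambda_h\subset I_{\varphi_h}^*$ not parallel to $L(\varphi_h,f_{\bar h})$, with the following property. For any $\lambda_h\in\Lambda_h$, there is a representation $R_v$ of $\G_v$ of dimension $64$ with
$$R_v|_{P_h}\cong A(\varphi_h,\lambda_h)\otimes U(\ell_hz_h)\quad\text{for all }h.$$
It is a deformation of $\theta\otimes\theta$ over a local $\C$-algebra $A$ of dimension $16$.
\end{lem}

\begin{proof}
As $f_{\bar h}$ differs from $f_h$ and $l_h$, there is a non-zero multiple $X$ of $X_h$ such that $f_{\bar h}=\C(X+Y)$. Let $\varphi=\varphi_h$ vanish on the monomials of odd degree in $X$, and take the values $15,-5,7,-45$ on $Y^6$, $X^2Y^4$, $X^4Y^2$, $X^6$. Then
$$\varphi\big((X+tY)^6\big)=15(t^2-1)^2(t^2-3).$$
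For $t=1+u$ this equals $15(-8u^2+10u^4+6u^5+u^6)$. So the values of $\varphi$ on $Y^k(X+Y)^{6-k}$, for $k=0,\dots,6$, are
$$0,\ 0,\ -8,\ 0,\ 10,\ 15,\ 15.$$
Hence $\varphi$ is adapted to $(\C(X+Y),\C Y)$. It is non-degenerate by Lemma \ref{lem:ideal}, since $-8\cdot15\neq10^2$. A direct check shows that the plane $I_\varphi$ contains
$$Q_+=5X^4+40X^2Y^2+11Y^4\quad\text{and}\quad Q_-=XY(5X^2+7Y^2).$$
Let $\Lambda_h$ be the annihilator of $Q_-$. It differs from $L(\varphi,f_{\bar h})$ because $X+Y$ does not divide $Q_-$.

The algebra $A=\C[x,y]/(Q_+(x,y),Q_-(x,y))$ has dimension $16$ and does not depend on $h$. For $p\in\C$, let $X$ act on $A$ as $x+pxy^2$ and let $Y$ act as $y$. This module is cyclic, and $Q\in I_\varphi$ acts as $pxy^2\,\partial_XQ(x,y)$. It is therefore $A(\varphi,\lambda)$, with $\lambda(Q)=p\,\varphi(XY^2\partial_XQ)$. We find $\lambda(Q_-)=0$ and $\lambda(Q_+)=-260p$. Choose $p$ so that $\lambda=\lambda_h$, and let $a_h\in A$ be the element by which $X_h$ then acts.

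By Section \ref{ss:fuchsian} there is a deformation $\tilde\theta:\Delta\to\PSL(2,A)$ of $\theta$ such that each $\tilde\theta(c_h)$ is diagonalizable with eigenvalues $e^{\pm(\ell_h/2+a_h)}$. Put
$$R_v=e^{\alpha_vy}\;\tilde\theta\otimes\theta,$$
again using lifts to $\SL(2)$ which agree modulo the maximal ideal. Its restriction to $P_h$ is a sum of four copies of $A$, with characters
$$\exp\big(\alpha_vy\pm(\ell_h/2+a_h)z_h\pm(\ell_h/2)z_h\big).$$
The automorphism $x\mapsto-x$ of $A$ fixes $y$ and sends $a_h$ to $-a_h$. Applying it to two of the summands gives the required isomorphism.
\end{proof}

\subsection{Choice of the framings}

An edge is \emph{resonant} if it joins a hyperbolic piece $M_v$ to a Seifert piece whose fibre, on that torus, vanishes in $H_1(M_v,\Q)$.

We now mark some edges, and direct each marked edge from a \emph{tail} to a \emph{head}. First mark the resonant edges, with tail at the hyperbolic end. Then repeat the following step as long as possible. If $v$ is a Seifert vertex with $k_v=0$ and exactly one half-edge at $v$ lies on an unmarked edge, mark this edge with tail $v$, and say that $v$ is \emph{pruned}.

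A pruned vertex has only Seifert neighbours, so every head is a Seifert vertex. A pruned vertex is the tail of exactly one edge. The head of that edge is pruned later or not at all.

At the end of the process, call a Seifert vertex \emph{special} if $k_v\neq0$ and all its edges are marked. A special vertex is not a tail, so no edge has two special ends.

\begin{lem}\label{lem:framings}
The homomorphisms $\alpha_v$ can be chosen so that, for every half-edge $h$ at $v$:
\begin{enumerate}
\item if $v$ is special, then $l_h\neq f_{\bar h}$;
\item if $v$ is not special, then $l_h=f_{\bar h}$ exactly when the edge is marked;
\item if the edge is unmarked, then $q_h>0$ on $l_h$ when $v$ is the head of a resonant edge, and $l_h$ is rational otherwise.
\end{enumerate}
At pruned vertices $\alpha_v$ is rational.
\end{lem}

\begin{proof}
At a hyperbolic vertex the marked edges are the resonant ones, and a generic rational $\alpha_v$ works. At a special vertex of valence $n$, take $t_h=r_h-k_v/n$.

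Let $v$ be a non-special Seifert vertex. Put $t_h=r_h$ on the marked edges. If all edges at $v$ are marked, then $k_v=0$, the $t_h$ are rational with sum zero, and we are done. Otherwise there are $n\geq1$ remaining half-edges. On these we need numbers $t_h\neq r_h$ with sum
$$T=-\sum_{h\text{ marked}}r_h.$$

If $v$ is the head of a resonant edge, then $\im T>0$. We take $t_h=T/n$, which differs from $r_h$ because $\im r_h\leq0$. If not, $T$ is rational. For $n\geq2$ a generic rational choice works. For $n=1$ we have $T-r_h=-k_v$, and this is not zero because the marking process has stopped.
\end{proof}

We fix these framings, and fix lengths $\ell_h$ at the special vertices. The factors $U(\ell_hz_h)$ of Lemma \ref{lem:special} must now be extended over the rest of $M$.

\begin{lem}\label{lem:U}
There are homomorphisms $\eta_h=\eta_{\bar h}:P_h\to\R$, equal to $\ell_hz_h$ for $h$ at a special vertex, and representations $U_v$ of the non-special vertex groups, such that $U_v|_{P_h}\cong U(\eta_h)$ for all $h$ at $v$.
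\end{lem}

\begin{proof}
Put $\eta_h=0$ on the unmarked edges. At a Seifert vertex which is neither special nor pruned, take $U_v$ trivial and $\eta_h=0$.

We treat the pruned vertices in the reverse of the order of pruning. We maintain the following property: on a marked edge with pruned tail, $\eta_h$ kills the fibre of one of the two ends. Let $v$ be pruned, and let $h$ be its half-edge on the edge with tail $v$. Then $\eta_h$ is already defined, and no value has yet been assigned to the other edges at $v$.

Suppose that $\eta_h$ kills $f_{\bar h}=l_h$. Then it is the restriction of a real multiple $\eta$ of $\alpha_v$, and we take $U_v=U(\eta)$. On any other half-edge $h'$ at $v$, the form $\eta$ kills $l_{h'}=f_{\bar h'}$.

Otherwise $\eta_h$ kills $f_h$ and is not zero, so $\eta_h=\pm\ell z_h$ with $\ell>0$. We take $U_v=\theta\otimes\theta$, where $\theta$ has boundary length $\ell$ at $h$. On the other half-edges at $v$ we get forms which kill the fibre of $M_v$.

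Finally let $v$ be hyperbolic. The head of a resonant edge $h$ at $v$ is not pruned, so $\eta_h$ kills $f_{\bar h}$. A multiple of the fibre spanning $f_{\bar h}$ bounds a $2$-chain in $M_v$. Intersection with this chain is a homomorphism $\G_v\to\Z$ which is non-zero on $P_h$, kills $f_{\bar h}$, and vanishes on the other peripheral groups. A real combination $\eta$ of these homomorphisms restricts to $\eta_h$ for all $h$ at $v$, and we take $U_v=U(\eta)$.
\end{proof}

\subsection{Gluing}\label{ss:gluing}

\begin{prop}\label{prop:toroidal}
If $M$ is decomposed as in Lemma \ref{lem:cover}, then $\pi_1(M)$ embeds in $\GL(4096,\C)$.
\end{prop}

\begin{proof}
We first choose a form $\varphi_h=\varphi_{\bar h}$ on every edge. By Lemma \ref{lem:framings}, each edge is of exactly one of the following types.
\begin{itemize}
\item[I.] It is unmarked, and its four lines are not all real. We use Lemma \ref{lem:match}(a).
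\item[II.] Both ends are non-special Seifert vertices, and the edge is either marked, or unmarked with four rational lines. We use Lemma \ref{lem:match}(c) or (b).
\item[III.] It is resonant, with non-special head. We use Lemma \ref{lem:match}(c).
\item[IV.] One end is special. We use the form of Lemma \ref{lem:special}.
\end{itemize}
In all cases the form is adapted to the framing at each non-special end. Proposition \ref{prop:piece} and Lemma \ref{lem:special} now give the lines $\Lambda_h$ at the hyperbolic and the special vertices.

At a non-special Seifert vertex $v$ we use Lemma \ref{lem:seifert}, with the following numbers $\beta_h$. On an edge of type III, choose $\beta_h$ so that $\Lambda_h$ meets $\Lambda_{\bar h}$. This is possible because $\lambda_h^1\notin L(\varphi_h,f_h)$. If $v$ has such an edge then $k_v\neq0$, so $v$ has a half-edge on an unmarked edge. That edge is of type I by Lemma \ref{lem:framings}(3). We choose $\beta_h$ on one such half-edge so that the sum at $v$ is zero. All other $\beta_h$ are zero.

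The lines $\Lambda_h$ and $\Lambda_{\bar h}$ now meet on every edge. In types I and IV they are not parallel, in type II both contain $0$, and in type III we have arranged it. Choose a common point $\lambda_h$ on each edge. At a non-special vertex this gives a representation $V_v$ of dimension $16$, and we put $R_v=V_v\otimes U_v$, with $U_v$ from Lemma \ref{lem:U}. At a special vertex we take the representation $R_v$ of Lemma \ref{lem:special}. On both sides of every torus, the restriction is isomorphic to $A(\varphi_h,\lambda_h)\otimes U(\eta_h)$.

We apply Lemma \ref{lem:bend} to $W_v=\End(R_v)$. Let $N_h$ be the action on the factor $A(\varphi_h,\lambda_h)$ of an element of $\ft_h$ outside $f_h\cup f_{\bar h}$. On edges of types I, II and III we put $x_h=N_h$ and $\psi_h=\tr(N_h\,\cdot)$ as before.

On an edge of type IV, let $\Theta_h$ act as $\mathrm{diag}(1,0,0,-1)$ on the factor $U(\eta_h)$. It commutes with $P_h$ and $N_h$, and satisfies $\tr\Theta_h=0$ and $\tr\Theta_h^2=32$. For a parameter $\nu\in\C$ put
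$$x_h=N_h+\nu\big(\Theta_h+\tfrac1{\sqrt2}\big),\qquad \psi_h=\tr\Big(\big(N_h+\nu(\Theta_h-\tfrac1{\sqrt2})\big)\,\cdot\Big).$$
Then $\psi_h(x_h)=\nu^2(32-64/2)=0$.

Let $h,h'$ be half-edges at $v$ and let $\gamma\in\G_v$, with $h\neq h'$ or $\gamma\notin P_h$. We claim that $\psi_h(\gamma x_{h'})$ is a non-zero polynomial in $\nu$. If $v$ is not special, its constant term is four times the trace \eqref{eq:trace}, which is not zero by (P1).

If $v$ is special, the coefficient of $\nu^2$ is $\tr(\Theta_h\,\gamma\Theta_{h'}\gamma^{-1})-32$. The operator $\Theta_h$ is $A$-linear. Modulo the maximal ideal, it is the action on $\C^2\otimes\C^2$ of an infinitesimal translation of unit speed along the axis of $\theta(c_h)$. Since $\dim A=16$, we get
$$\tr(\Theta_h\,\gamma\Theta_{h'}\gamma^{-1})=\pm32\cosh d,$$
where $d$ is the distance between the axes of $\theta(c_h)$ and $\theta(\gamma c_{h'}\gamma^{-1})$. These are distinct lifts of boundary geodesics of the base, so $d>0$. This proves the claim.

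For $\nu$ outside a countable set, Lemmas \ref{lem:bend} and \ref{lem:kernel} now give a faithful representation of dimension $64^2=4096$.
\end{proof}

\subsection{When the manifold is geometric}

\begin{prop}\label{prop:geometric}
The fundamental group of a closed orientable geometric $3$-manifold embeds in $\GL(178,\C)$.
\end{prop}

\begin{proof}
The isometry groups of $S^3$, $\mathbb E^3$, $\mathbb H^3$, $S^2\times\R$ and $\mathbb H^2\times\R$ embed in $\GL(5,\R)$. Those of Nil and Sol have at most eight components, and their identity components $\mathrm{Nil}\rtimes\mathrm{SO}(2)$ and Sol embed in $\GL(4,\R)$. Inducing gives dimension at most $32$.

There remains the geometry $\widetilde{\SL}(2,\R)$. After a cover of degree at most two, the group $\G$ is a central extension by $\Z$ of a cocompact Fuchsian group $\Delta$, and its Euler class spans $H^2(\Delta,\C)$. Let the base orbifold have genus $g$, cone orders $p_j$ and Euler characteristic $\chi\leq-1/42$. For $W=\Sym^{2k}\C^2$ with $k\geq1$, the groups $H^0(\Delta,W)$ and $H^2(\Delta,W)$ vanish, so
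$$\dim H^1(\Delta,W)=(2k+1)(2g-2)+\sum_j\big(2k-2\lfloor k/p_j\rfloor\big)\geq-2k\chi-2.$$
This is positive for $k=43$. By Poincar\'e duality there are cocycles $a\in Z^1(\Delta,W^*)$ and $a'\in Z^1(\Delta,W)$ whose cup product is non-zero in $H^2(\Delta,\C)$.

This class is a multiple of the Euler class, so it vanishes on $\G$. Hence there is a function $c$ on $\G$ such that
$$\gamma\longmapsto\begin{pmatrix}1&a(\gamma)\gamma_W&c(\gamma)\\0&\gamma_W&a'(\gamma)\\0&0&1\end{pmatrix}$$
is a representation, of dimension $89$. Here $\gamma_W$ is the action of $\gamma$ on $W$. The representation does not descend to $\Delta$, where the cup product is non-zero. So the fibre maps to a non-trivial unipotent matrix, which has infinite order. Since $\Delta$ acts faithfully on $W$, the representation is faithful. Inducing gives dimension at most $178$.
\end{proof}

\subsection{Conclusion}

A faithful representation of a subgroup of index two induces a faithful representation of twice the dimension. By Lemma \ref{lem:cover} and Propositions \ref{prop:toroidal} and \ref{prop:geometric}, the group of every closed orientable prime $3$-manifold therefore embeds in $\GL(8192,\C)$.

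A free product of finitely many countable subgroups $\G_i$ of $\GL(n,\C)$ embeds in $\GL(n+1,\C)$. This is a theorem of Nisnevich \cite{Nis}, and it also follows from Lemma \ref{lem:bend}. Indeed, take a star with leaves $\G_i$, trivial edge groups, and a trivial group at the centre, which is the base vertex. Let $\G_i$ act on $\C^n\oplus\C$, so that no non-trivial element is scalar. Among the tuples $(x_i,\psi_i)$ with $\psi_i(x_i)=0$, a very general one satisfies $\psi_i(x_j)\neq0$ for $i\neq j$, and $\psi_i(\gamma x_i)\neq0$ for $1\neq\gamma\in\G_i$. These are the hypotheses of the lemma.

By the prime decomposition, the group of every closed orientable $3$-manifold embeds in $\GL(8193,\C)$. A compact orientable $3$-manifold with boundary is a retract of its double, so the same bound holds for it. By Scott's compact core theorem \cite{ScottCore}, it holds for every orientable $3$-manifold with finitely generated group. Using the orientation cover, every finitely generated $3$-manifold group embeds in $\GL(N,\C)$ with $N=16386$.

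The last step is Mal'cev's local argument \cite{Malcev}. For an arbitrary $M$, the countable group $\pi_1(M)$ is an increasing union of finitely generated subgroups. Each is the group of a cover of $M$, so it embeds in $\GL(N,\C)$. An ultraproduct of these embeddings is an embedding of $\pi_1(M)$ in $\GL(N,F)$, where $F$ is a non-principal ultrapower of $\C$. The matrix entries generate a countable field of characteristic zero, and such a field embeds in $\C$. This proves Theorem \ref{thm:general}. \qed

\end{document}
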